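# Generic rigidity and global rigidity are universal in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d\ge4$. We turn any matrix $A$ of affine integer forms, in polynomial time, into a graph whose generic frameworks in $\mathbb R^d$ have exactly $\dim\ker A$ degrees of freedom. It follows that generic rigidity and generic global rigidity in $\mathbb R^d$ are each equivalent to identity testing for arbitrary symbolic determinants. A good characterization of either property, or of minimal global rigidity, would therefore imply new circuit lower bounds. Unconditionally, the $d$-dimensional rigidity matroids have every rational matroid as a minor, and they are not the unique maximal matroids for any finite list of circuits.

## 1. Introduction

A graph $G=(V,E)$ is *rigid* (*globally rigid*) in $\mathbb R^d$ if the edge lengths of a generic placement determine the placement locally (globally) up to congruence. Let $\mathcal R_d(G)$ be the row matroid of the generic rigidity matrix, and let $r_d(G)$ be its rank. For $|V|\ge d+1$, the graph is rigid exactly when $r_d(G)=d|V|-\binom{d+1}2$ [AR]. The central problem of the subject is to characterize rigid and globally rigid graphs combinatorially. It is listed as open for all $d\ge3$ in the survey [CJJT].

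### Previous results

For $d\le2$ both properties have good characterizations and deterministic polynomial algorithms [PG, La, LY, JJ]. For $d=3$, Clinch, Jackson and Tanigawa [CJT] characterized a matroid that is conjectured to equal $\mathcal R_3$.

For general $d$, both properties have randomized polynomial algorithms and lie in NP. For global rigidity this rests on the stress matrix criterion of Connelly [Co] and Gortler, Healy and Thurston [GHT]. Garamvölgyi and Jordán [GJ] used the determinant of a linear combination of stress matrices to prove that minimally globally rigid graphs are sparse. Later, such graphs were shown to be $\mathcal R_{d+1}$-independent [GJJ], all $d(d+1)$-connected graphs were shown to be globally rigid [Vi], and globally linked pairs in the plane were characterized [JoT].

Jackson and Tanigawa [JaT] conjectured a rank formula for $\mathcal R_d$ based on the circuits $K_{d+2}$ and $K_{d+2,d+2}$. Bulavka and Tancer [BT] disproved it for $d\ge5$ and left open whether another finite list of circuits works.

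Hardness and universality theorems are known for frameworks with specially chosen coordinates or lengths [Sa, Ab, KM]. To my knowledge, none was known for generic rigidity or generic global rigidity in any dimension.

### New results

A *symbolic matrix* is a matrix $A=A_0+x_1A_1+\dots+x_kA_k$, where the $A_i$ are integer matrices. Its rank is taken over $\mathbb Q(x_1,\dots,x_k)$. *Edmonds' problem* [Ed] asks whether a square symbolic matrix is nonsingular. It is not known to be in coNP.

**Theorem 1.** *Fix $d\ge4$. Given an $m\times n$ symbolic matrix $A$, one can construct in deterministic polynomial time a simple graph $G=(V,E)$ with $|V|\ge d+1$,*
$$|E|=d|V|-\tbinom{d+1}2+m-n,\qquad r_d(G)=d|V|-\tbinom{d+1}2-(n-\operatorname{rk}A).$$

**Theorem 2.** *Fix $d\ge4$. The following problems are equivalent under deterministic polynomial-time many-one reductions:*

1. *Edmonds' problem;*
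2. *deciding whether a graph is rigid in $\mathbb R^d$;*
3. *deciding whether a graph is globally rigid in $\mathbb R^d$.*

*Edmonds' problem also reduces to recognizing minimally rigid graphs, and to recognizing minimally globally rigid graphs, in $\mathbb R^d$.*

Thus rigidity or global rigidity has a good (NP $\cap$ coNP) characterization in one dimension $d\ge4$ if and only if Edmonds' problem has one. In that case both properties have one in every dimension.

Kabanets and Impagliazzo [KI] proved that if singularity of symbolic matrices is in NP, then either $\mathrm{NEXP}\not\subseteq\mathrm{P/poly}$ or the permanent has no polynomial-size arithmetic formulas over $\mathbb Z$. So a four-dimensional analogue of the Lovász–Yemini or Jackson–Jordán theorem, with efficiently checkable obstructions, would prove that one of these lower bounds holds.

Some kinds of characterization can be excluded outright. For a family $\mathcal X$ of graphs, an *$\mathcal X$-matroid* is a matroid on $E(K_n)$ in which every copy of a member of $\mathcal X$ is a circuit. Matroids are ordered by inclusion of their families of independent sets.

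**Theorem 3.** *Fix $d\ge4$.*

*(a) A matroid is a minor of some $\mathcal R_d(K_n)$ if and only if it is representable over $\mathbb Q$.*

*(b) For every prime $\ell$, there is a minimally rigid graph in $\mathbb R^d$ whose generic rigidity matrix has dependent rows in characteristic $\ell$.*

*(c) Neither rigidity nor global rigidity in $\mathbb R^d$ is definable in counting monadic second-order logic, even with quantification over edge sets.*

*(d) For every finite family $\mathcal X$ and all large $n$, the matroid $\mathcal R_d(K_n)$ is not the unique maximal $\mathcal X$-matroid.*

Part (d) answers the question left open in [BT] and includes the case $d=4$ of the Jackson–Tanigawa conjecture.

### Method

To encode algebra, one must make the same coefficient appear in many equations, although all vertices are generic. We start from the description of motions of complete bipartite frameworks by quadrics [BR, W2]. It gives a gadget imposing two equations with a common coefficient, and from it we build one imposing three. Three copies of the latter simulate a bar to the intersection point of two planes in $\mathbb R^4$. This point is not a vertex, but it can be used arbitrarily often. Such virtual points can be in special position, so they support the classical arithmetic constructions of von Staudt.

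## 2. Velocity fields and gadgets

Sections 2–4 are valid over any field $\mathbb F$ of infinite transcendence degree over its prime field. Only Theorem 3(b) needs a field other than $\mathbb R$.

We use the standard projective form of infinitesimal rigidity. Let $W=\mathbb F^{d+1}$. Each vertex $v$ has a vector $p_v\in W$, and all coordinates are algebraically independent over the prime field. A *velocity field* assigns to each vertex a linear form $f_v\in W^*$ with $f_v(p_v)=0$. Its *strains* are
$$\varepsilon(u,v)=f_u(p_v)+f_v(p_u).$$
A *motion* of a graph is a velocity field with zero strain on every edge.

To compare with the usual definition, write $p_v=s_v(\bar p_v,1)$ and $f_v(y,y_0)=s_v\,\dot p_v\cdot(y-y_0\bar p_v)$. Then
$$\varepsilon(u,v)=-s_us_v(\dot p_u-\dot p_v)\cdot(\bar p_u-\bar p_v).$$
Hence the motions of $G$ form a space of dimension $d|V|-r_d(G)$.

A velocity field is *trivial* if $f_v=\Theta(p_v,\cdot)$ for an alternating form $\Theta$ on $W$. All its strains vanish.

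The *cone* of $G$ is obtained by adding a vertex $v_0$ adjacent to all vertices. Whiteley's coning formula [W1] is
$$r_{d+1}(\operatorname{cone}G)=r_d(G)+|V|.\tag{1}$$
It holds over $\mathbb F$. Indeed, trivial motions attain every value of $f_{v_0}$, and the motions with $f_{v_0}=0$ are the motions of $G$ in the quotient space by $p_{v_0}$. So coning increases the dimension of the motion space by $d+1$, which is (1).

By (1), it suffices to prove Theorem 1 for $d=4$. **Until Section 5, $d=4$ and $\dim W=5$.** The vectors of any five vertices form a basis of $W$. This gives the following fact.

**Vertex addition.** *When a velocity field is extended to a new vertex, its strains to at most four old vertices can be prescribed arbitrarily. Four prescribed strains determine the extension.*

In particular, the motions of $K_4$ form a space of dimension $4+3+2+1=10$. They are all trivial, since the alternating forms have dimension $10$ and an alternating form whose radical has dimension at least four is zero. Attaching further vertices of degree four creates no nontrivial motions.

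A *formal point* is a formal linear combination $\xi=\sum\xi_vv$ of vertices. Put $p_\xi=\sum\xi_vp_v$ and $f_\xi=\sum\xi_vf_v$. The strain extends to the symmetric bilinear form
$$\varepsilon(\xi,\eta)=f_\xi(p_\eta)+f_\eta(p_\xi).$$
Note that $f_\xi(p_\xi)$ need not vanish. A *constraint* is an equation $\varepsilon(\xi,\eta)=0$. An edge is the constraint given by its two ends.

We create vertices in sequence. At each stage, the *current field* is generated by the coordinates of the existing vertices. Formal points given as input to a construction have coefficients in the current field.

**Definition.** A *gadget* on the existing vertex set $V$ consists of a set $P$ of new vertices and a list $C$ of constraints on $V\cup P$. It *enforces* a list $L$ of constraints on $V$ if the following hold.

- **(G1)** A velocity field on $V$ extends to one on $V\cup P$ satisfying $C$ if and only if it satisfies $L$. The extension is then unique.
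- **(G2)** $|C|=4|P|+|L|$.

The coefficients of $L$ may depend on the positions of the new vertices. A gadget is *graphical* if all its constraints are edges.

Replacing some constraints of a gadget by a further gadget that enforces them preserves (G1) and (G2).

**Lemma 4.** *Let $\mathcal N$ be a space of bilinear forms on $W$ defined over the current field. Let $\mathcal N_0$ be its subspace of alternating forms, and put $s=\dim\mathcal N-\dim\mathcal N_0$. For $s$ new vertices $v_1,\dots,v_s$, the map*
$$M\mapsto\bigl(M(p_{v_i},p_{v_i})\bigr)_{i=1}^s$$
*sends $\mathcal N$ onto $\mathbb F^s$ with kernel $\mathcal N_0$.*

*Proof.* The functions $y\mapsto M(y,y)$ form an $s$-dimensional space, with a basis $Q_1,\dots,Q_s$ defined over the current field. Linearly independent functions have a nonsingular evaluation matrix at some points. Thus $\det(Q_i(y_j))$ is a nonzero polynomial over the current field, and it does not vanish at $y_j=p_{v_j}$. ∎

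## 3. Three gadgets

### The core

Let $a,a'$ be distinct existing vertices. The *core on $(a,a')$* has a set $Z$ of four new vertices, a set $B$ of five new vertices, and all $30$ edges between $\{a,a'\}\cup Z$ and $B$.

Let $h\in W^*$ be a nonzero form vanishing at $p_z$ for all $z\in Z$, and put
$$c=h(p_a)/h(p_{a'}).$$
This is a nonconstant rational function of the new coordinates. Hence $c$ is transcendental over the field that was current before the core was added. In particular $c\ne0$.

The motions of the core correspond bijectively to the bilinear forms $M$, not necessarily symmetric, with $M(p_v,p_v)=0$ at all its eleven vertices. The correspondence is
$$f_v=M(p_v,\cdot)\quad(v\in\{a,a'\}\cup Z),\qquad f_b=-M(\cdot,p_b)\quad(b\in B).\tag{2}$$
Indeed, the $p_b$ form a basis, so the second formula defines $M$. The edge constraints are then equivalent to the first formula.

For a formal point $u$ and $v\in\{a,a'\}\cup Z$, we have $\varepsilon(v,u)=f_u(p_v)+M(p_v,p_u)$. So the four constraints $\varepsilon(z,u)=0$, $z\in Z$, hold exactly when
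$$f_u+M(\cdot,p_u)=\mu h\quad\text{for some scalar }\mu.\tag{3}$$
In that case
$$\varepsilon(a,u)=\mu h(p_a),\qquad\varepsilon(a',u)=\mu h(p_{a'}).\tag{4}$$

**Lemma 5 (double gadget).** *Let $u_1,u_2$ be formal points such that $p_a,p_{a'},p_{u_1},p_{u_2}$ are linearly independent. Let $D(a,a';u_1,u_2)$ consist of the core on $(a,a')$ and the eight constraints $\varepsilon(z,u_i)=0$, $z\in Z$. This gadget enforces*
$$\varepsilon(a,u_i)=c\,\varepsilon(a',u_i)\qquad(i=1,2).$$

*Proof.* The two equations are necessary by (4). Suppose a velocity field on the old vertices satisfies them. Then (4) determines a scalar $\mu_i$ for each $u_i$. By (2) and (3), the extensions correspond to the forms $M$ satisfying
$$M(p_a,\cdot)=f_a,\quad M(p_{a'},\cdot)=f_{a'},\quad M(\cdot,p_{u_i})=\mu_ih-f_{u_i}\quad(i=1,2)\tag{5}$$
and $M(p_v,p_v)=0$ for the nine vertices $v\in Z\cup B$.

Conditions (5) prescribe two rows and two columns of $M$. They agree on the four common entries by (4). Put $X=\langle p_a,p_{a'}\rangle$ and $Y=\langle p_{u_1},p_{u_2}\rangle$. The solutions of (5) form a coset of the nine-dimensional space
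$$\mathcal N=\{M:M(X,W)=0=M(W,Y)\}.$$
An alternating form in $\mathcal N$ has the four-dimensional space $X+Y$ in its radical, so it is zero. By Lemma 4, the nine remaining conditions have exactly one solution in the coset. Finally, $38=4\cdot9+2$ gives (G2). ∎

**Lemma 6 (triple gadget).** *For five distinct vertices $a,a',s_1,s_2,s_3$, there is a graphical gadget $T(a,a';\{s_1,s_2,s_3\})$ enforcing*
$$\varepsilon(a,s_i)=c\,\varepsilon(a',s_i)\qquad(i=1,2,3),$$
*where $c$ is transcendental over the previously current field.*

*Proof.* Add the core on $(a,a')$ and three new vertices $u_1,u_2,u_3$. Join $u_i$ to all of $Z$ and to $s_i$. So far there are $12$ new vertices and $45$ edges.

Fix a velocity field on the old vertices. We claim that its extensions satisfying these edges correspond bijectively to the triples $(\mu_1,\mu_2,\mu_3)\in\mathbb F^3$, where $\mu_i$ is the scalar in (3) for $u_i$.

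For a given triple we must have $f_{u_i}=\mu_ih-M(\cdot,p_{u_i})$. The conditions on $M$ are
$$M(p_a,\cdot)=f_a,\qquad M(p_{a'},\cdot)=f_{a'},\tag{6}$$
$$M(p_v,p_v)=0\quad(v\in Z\cup B),\qquad M(p_{u_i},p_{u_i})=\mu_ih(p_{u_i}),\tag{7}$$
$$M(p_{s_i},p_{u_i})=\mu_ih(p_{s_i})+f_{s_i}(p_{u_i}).\tag{8}$$
The last equations in (7) say that $f_{u_i}(p_{u_i})=0$, and (8) expresses the edges $s_iu_i$.

Put $X=\langle p_a,p_{a'}\rangle$. The solutions of (6) form a coset of $\mathcal N=\{M:M(X,W)=0\}$, which has dimension $15$. Its subspace $\mathcal N_0$ consists of the alternating forms on $W/X$ and has dimension $3$. By Lemma 4, the twelve conditions (7) leave a coset of $\mathcal N_0$.

The map $\Theta\mapsto(\Theta(p_{s_i},p_{u_i}))_i$ from $\mathcal N_0$ to $\mathbb F^3$ is bijective. Indeed, its determinant is a polynomial in the $p_{u_i}$. This polynomial is nonzero at $p_{u_i}=p_{s_{i+1}}$ (indices modulo $3$), because the $p_{s_i}$ form a basis of $W/X$. Hence (8) selects exactly one $M$, proving the claim.

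Now add the gadgets $D(s_i,u_i;a,a')$ for $i=1,2,3$, with coefficients $c_i\ne0$. By Lemma 5 and (4), they impose
$$\varepsilon(a,s_i)=c_i\mu_ih(p_a),\qquad\varepsilon(a',s_i)=c_i\mu_ih(p_{a'}).$$
These equations have a solution $\mu_i$ exactly when $\varepsilon(a,s_i)=c\,\varepsilon(a',s_i)$, and the solution is unique. Finally, $45+6=4\cdot12+3$ gives (G2). ∎

Let $S,U$ be disjoint triples of vertices. The spans $W_S,W_U$ of their vectors satisfy $W_S+W_U=W$ and $\dim(W_S\cap W_U)=1$. Let $\xi(S,U)$ be a formal point supported on $S$ whose vector spans this intersection. It is unique up to scale.

**Lemma 7 (virtual bar).** *Let $\xi=\xi(S,U)$, and let $q\notin S\cup U$ be a vertex. There is a graphical gadget that enforces $\varepsilon(\xi,q)=0$ on velocity fields whose restriction to $S\cup U$ is trivial.*

*Proof.* Add two vertices $q_1,q_2$. Then add, in this order,
$$T(q_1,q;S),\qquad T(q_2,q;S),\qquad T(q_2,q_1;U),$$
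with coefficients $c_1,c_2,c_3$. These are nonzero, and $c_2\ne c_1c_3$ because $c_3$ is transcendental over a field containing $c_1$ and $c_2$.

Subtracting a trivial velocity field changes no strain, so we may assume that $f$ vanishes on $S\cup U$. Then $\varepsilon(\xi,q)=f_q(p_\xi)$, and the nine enforced constraints say
$$f_{q_1}=c_1f_q\text{ on }W_S,\qquad f_{q_2}=c_2f_q\text{ on }W_S,\qquad f_{q_2}=c_3f_{q_1}\text{ on }W_U.\tag{9}$$
Evaluating at $p_\xi$ gives $(c_2-c_1c_3)f_q(p_\xi)=0$. So $f_q(p_\xi)=0$ is necessary.

Conversely, suppose $f_q(p_\xi)=0$. Then there is $\sigma\in W^*$ that equals $f_q$ on $W_S$ and vanishes on $W_U$. The solutions of (9) are exactly
$$f_{q_1}=c_1\sigma+\tau,\qquad f_{q_2}=c_2\sigma+c_3\tau,$$
where $\tau\in W^*$ vanishes on $W_S$. The conditions $f_{q_i}(p_{q_i})=0$ prescribe $\tau(p_{q_1})$ and $\tau(p_{q_2})$. Exactly one $\tau$ satisfies them, since the vectors of $S\cup\{q_1,q_2\}$ form a basis. Finally, $9=4\cdot2+1$ gives (G2). ∎

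## 4. Encoding linear systems

An *elementary system* in unknowns $y_1,\dots,y_N$ and parameters $x_1,\dots,x_k$ is a set of equations of the forms
$$y_i=0,\qquad y_i=y_j,\qquad y_i=x_\nu y_j,\qquad y_i+y_j=y_l,\tag{10}$$
where $i,j,l$ are distinct.

**Proposition 8.** *Given an elementary system $\Sigma$, one can construct in polynomial time a simple graph $G_\Sigma=(V,E)$ with $|E|=4|V|-10-N+|\Sigma|$ and motion space of dimension $10+s$. Here $s$ is the dimension of the solution space of $\Sigma$ when the $x_\nu$ are indeterminates over the prime field. The graph does not depend on $\mathbb F$.*

The proof occupies the next three subsections.

### The base graph

Start with a triangle $g_1g_2g_3$. Add vertices $o,w_1,\dots,w_N$, each joined to the three vertices of the triangle.

An *anchor for $w_j$* is a new triple $U$ of vertices, each joined to $g_1,g_2,g_3,w_j$. An *anchor for $g_2$* is a new triple $U$ of vertices, each joined to $g_1,g_2,g_3,o$. Add one anchor for each $w_j$ and then $k+1$ anchors for $g_2$. Call the resulting graph $H$. It has $4|V(H)|-10-N$ edges. For the rest of this section, we consider only velocity fields that restrict to motions of $H$.

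For an anchor $U$ for $v$, put $S=\{g_1,v,g_3\}$. Every motion of $H$ is trivial on $S\cup U$, because these vertices lie in a $K_4$ with three vertices of degree four attached. We may normalize
$$\xi(S,U)=g_1-\gamma v+\delta g_3.\tag{11}$$
The coefficient $\gamma$ is transcendental over the field that was current before $U$ was added. To see this, express the last vector of $U$ in the basis formed by the other five vectors of $S\cup U$. Its five coordinates are algebraically independent over that field, and $-\gamma$ is a ratio of two of them.

Let $\gamma_j$ be the coefficient of the anchor for $w_j$. Let $\gamma_0,\gamma'_1,\dots,\gamma'_k$ be those of the anchors for $g_2$, in order. Define
$$e_*=g_1,\qquad e_0=\gamma_0g_2,\qquad e_j=\gamma_jw_j\quad(1\le j\le N),\qquad t_\nu=\gamma'_\nu/\gamma_0.$$
The scalars $t_1,\dots,t_k$ are algebraically independent over the prime field. For a motion of $H$, put
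$$y_j=\varepsilon(e_j,o)\qquad(1\le j\le N).$$
By vertex addition, $(y_1,\dots,y_N)$ identifies the motions of $H$ modulo trivial motions with $\mathbb F^N$.

### Available points

Let $\xi$ be a nonzero formal point supported on $\{g_1,g_2,g_3,w_1,\dots,w_N\}$. Call $\xi$ *available* if, at any later stage and for any vertex $q$ that is either $o$ or outside $H$, some graphical gadget enforces $\varepsilon(\xi,q)=0$.

The vertices $g_i$ and $w_j$ are available, using a single edge. The points (11) are available by Lemma 7. Availability is unaffected by nonzero scaling.

**Lemma 9.** *Let $\alpha_1,\alpha_2,\beta_1,\beta_2$ be available points supported on a common triple $J\subseteq\{g_1,g_2,g_3,w_1,\dots,w_N\}$. Suppose that $\langle\alpha_1,\alpha_2\rangle$ and $\langle\beta_1,\beta_2\rangle$ are distinct two-dimensional subspaces of $\mathbb F^J$. Then a point $\zeta$ spanning their intersection is available.*

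*Proof.* Given $q$, add a vertex $q'$, the edge $qq'$, the two constraints $\varepsilon(\alpha_i,q')=0$, and the gadget $D(q',q;\beta_1,\beta_2)$. Lemma 5 applies because the vectors of $J\cup\{q,q'\}$ form a basis.

Apart from the edge $qq'$, these constraints say that the linear form $\varepsilon(\cdot,q')$ on $\mathbb F^J$ vanishes on $\langle\alpha_1,\alpha_2\rangle$ and equals $c\,\varepsilon(\cdot,q)$ on $\langle\beta_1,\beta_2\rangle$. Such a form exists exactly when $\varepsilon(\zeta,q)=0$, and it is then unique. Together with $\varepsilon(q,q')=0$, it prescribes four strains at $q'$, so it determines exactly one $f_{q'}$. This proves (G1), and $1+2+2=4+1$ gives (G2).

Every constraint used is an edge or pairs an available point with a new vertex. Replacing each constraint of the second kind by its graphical gadget completes the proof. ∎

We apply Lemma 9 in three ways.

First, for a point $\xi$ as in (11), intersect $\langle\xi,g_3\rangle$ with $\langle g_1,v\rangle$. This makes $g_1-\gamma v$ available. So the following points are available:
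$$e_*-e_j\quad(0\le j\le N),\qquad e_*-t_\nu e_0\quad(1\le\nu\le k).$$

Second, suppose $e_i-\lambda e_j$ and $e_j-\lambda'e_l$ are available, with $i,j,l$ distinct. Intersecting their span with $\langle e_i,e_l\rangle$ makes $e_i-\lambda\lambda'e_l$ available. Using $e_*$ as the middle point gives $e_i-e_j$ for distinct $i,j\in\{0,\dots,N\}$, and $e_i-t_\nu e_0$ for $i\ge1$. Using $e_0$ as the middle point then gives $e_i-t_\nu e_j$ for distinct $i,j\ge1$.

Third, for distinct $i,j,l\ge1$, the point $e_i+e_j-e_l$ is available because it spans
$$\langle e_i,\ e_j-e_l\rangle\cap\langle e_j,\ e_i-e_l\rangle.$$

These derivations have bounded depth, so the resulting gadgets have bounded size. As graphs, they depend only on the indices involved. No coordinates need to be computed to construct them.

### Proof of Proposition 8

With $t_\nu$ in place of $x_\nu$, each equation in (10) reads $\varepsilon(\xi,o)=0$, where $\xi$ is one of the available points
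$$e_i,\qquad e_i-e_j,\qquad e_i-t_\nu e_j,\qquad e_i+e_j-e_l.$$
Obtain $G_\Sigma$ by attaching to $H$ the corresponding gadget for each equation of $\Sigma$. The graph is simple: an equation $y_i=0$ gives the edge $w_io$, and all other gadgets consist of distinct edges incident with their own new vertices.

Property (G2) gives the number of edges. By (G1), the motions of $G_\Sigma$ correspond bijectively to the motions of $H$ whose vector $y$ solves $\Sigma$ at $x=t$. Since the $t_\nu$ are algebraically independent, this space has dimension $10+s$. ∎

### Proof of Theorem 1

Start with unknowns $y_1,\dots,y_n$. Compute the $m$ entries of $A(x)(y_1,\dots,y_n)^T$ by a sequence of steps, each defining one new unknown. A step copies an earlier unknown, multiplies one by some $x_\nu$, or adds or subtracts two distinct earlier unknowns. Each step is one equation of the form (10).

Zero is obtained by copying and subtracting, and integer multiples by repeated doubling and adding. Hence polynomially many steps suffice. Place the $m$ results in distinct new unknowns, and add the $m$ equations setting them to zero. Call the edges for these last equations the *output edges*.

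If there are $N$ unknowns in total, the system has $N-n+m$ equations, and its solution space is isomorphic to $\ker A$. Proposition 8 gives the theorem for $d=4$. Coning $d-4$ times and applying (1) gives it for all $d\ge4$. ∎

## 5. Proof of Theorem 2

**Edmonds' problem reduces to rigidity.** For square $A$, the graph of Theorem 1 has exactly $d|V|-\binom{d+1}2$ edges. It is rigid, and then minimally rigid, exactly when $\det A\ne0$.

**Rigidity reduces to global rigidity.** We use two known results.

- Hendrickson [He]: a globally rigid graph in $\mathbb R^d$ with at least $d+2$ vertices remains rigid after the deletion of any edge.
- Tanigawa [Ta, Lemma 4.1]: let $v$ have degree at least $d+1$ in $F$. If $F-v$ is rigid in $\mathbb R^d$, and becomes globally rigid when the neighbours of $v$ are made pairwise adjacent, then $F$ is globally rigid.

Let $G$ have vertex set $V=\{v_1,\dots,v_n\}$, where we may assume $n\ge d+1$. Choose sets $N_i\subseteq V$ with $v_i\in N_i$, where $|N_1|=|N_n|=d$ and $|N_i|=d-1$ otherwise. Form $G^+$ by adding a path $z_1\cdots z_n$ of new vertices and joining $z_i$ to $N_i$. This adds $n$ vertices and $dn+1$ edges. We claim that $G^+$ is globally rigid exactly when $G$ is rigid.

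Suppose $G$ is not rigid. Deleting one new edge from $G^+$ leaves a graph of rank at most $r_d(G)+dn$, which is not rigid. By Hendrickson's theorem, $G^+$ is not globally rigid.

Suppose $G$ is rigid. Let $F_i$ be the subgraph of $G^+$ induced by $V\cup\{z_1,\dots,z_i\}$, with $z_i$ additionally joined to all of $N_i\cup\dots\cup N_n$. Then $z_i$ has degree at least $d+1$ in $F_i$. The graph $F_i-z_i$ is rigid, since it arises from $G$ by successively adding vertices of degree $d$. Making the neighbours of $z_i$ pairwise adjacent in $F_i-z_i$ gives a complete graph if $i=1$, and a graph with spanning subgraph $F_{i-1}$ if $i>1$. By Tanigawa's lemma and induction, $F_n=G^+$ is globally rigid.

If $G$ comes from a square matrix, then $G^+$ has $d|V(G^+)|-\binom{d+1}2+1$ edges. By Hendrickson's theorem no proper spanning subgraph of $G^+$ is globally rigid. So $G^+$ is minimally globally rigid exactly when $\det A\ne0$.

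**Global rigidity reduces to Edmonds' problem.** This direction uses standard tools and works for every $d$. Assume $n=|V|\ge d+2$.

A *stress* is a vector $\omega$ in the left kernel of the rigidity matrix. Its *stress matrix* $\Omega$ is the Laplacian of $G$ with edge weights $\omega$. By [Co, GHT], $G$ is globally rigid exactly when a generic framework has a stress with $\operatorname{rk}\Omega=n-d-1$. The kernel of the symmetric matrix $\Omega$ contains the affine functions of the positions, and these take arbitrary values on the first $d+1$ vertices. So the rank condition says that $\det\Omega'\ne0$, where $\Omega'$ omits the first $d+1$ rows and columns.

Take the usual rigidity matrix with indeterminate coordinates. For $i=1,\dots,d$, delete the columns of coordinates $i,\dots,d$ of $v_i$, and call the result $R$. The trivial motions project isomorphically onto these $\binom{d+1}2$ coordinates, as one checks by placing $v_1$ at the origin and $v_2,\dots,v_d$ at the first $d-1$ unit vectors. Hence $G$ is rigid exactly when the polynomial $\Delta=\det(R^TR)$ is nonzero.

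For a vector $y$ of new indeterminates indexed by $E$, put
$$\omega_e=\det\begin{pmatrix}R^TR&R^Ty\\R_e&y_e\end{pmatrix},$$
where $R_e$ is row $e$ of $R$. If $G$ is rigid, then at a generic placement
$$\omega=\Delta\,\bigl(y-R(R^TR)^{-1}R^Ty\bigr),$$
which ranges over all stresses as $y$ ranges over $\mathbb R^E$. Thus $G$ is globally rigid exactly when the integer polynomial $\Phi=\Delta\cdot\det\Omega'(\omega)$ is nonzero.

Determinants have algebraic branching programs constructible in polynomial time [MV]. Such programs can be concatenated and substituted for the edge labels of other programs. Since $\Phi$ involves a bounded number of levels of substitution, it has a program constructible in polynomial time. Valiant's construction [Va] converts this program into a symbolic matrix with determinant $\Phi$. ∎

## 6. Proof of Theorem 3

### (a) Minors

The generic coordinates can be specialized to rational numbers so that every nonzero minor of the rigidity matrix stays nonzero. Hence $\mathcal R_d(K_n)$ and all its matroid minors are representable over $\mathbb Q$.

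Conversely, represent a rational matroid by the rows of an integer matrix $A$, and take the graph of Theorem 1. Let $E_0$ be the set of its edges other than the output edges. Keeping only a set $I$ of output edges imposes only the corresponding rows $A_I$. By Proposition 8 and (1),
$$r_d(E_0\cup I)-r_d(E_0)=\operatorname{rk}A_I.$$
So contracting $E_0$ gives the required matroid.

### (b) Characteristic

Apply the construction to the $1\times1$ matrix $(\ell)$. This matrix has rank one in characteristic zero and rank zero in characteristic $\ell$. The graph is the same in both cases, and Proposition 8 and (1) hold in both.

### (c) Definability

Consider graphs with a fixed number of labelled boundary vertices. Given a graph property, call two such graphs equivalent if gluing any third one to them along the boundary gives the same answer to the property. By Courcelle's theorem [Cou], a property definable in the stated logic has finitely many equivalence classes.

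For $a\ge1$, let $\Sigma_a$ be an elementary system without parameters that computes $2^ay_1$ in auxiliary unknowns and equates the result with $y_2$. Let $G_{a,b}$ be the graph of $\Sigma_a\cup\Sigma_b$, using disjoint auxiliary unknowns, coned $d-4$ times. It is rigid exactly when $a\ne b$.

Take as boundary the vertices $g_1,g_2,g_3,o,w_1,w_2$, the anchors for $g_2,w_1,w_2$, and the cone vertices. A gadget meets $H$ only in boundary vertices and in the vertices and anchors of the unknowns in its equation. So $G_{a,b}$ is glued along this boundary from one graph depending only on $a$ and one depending only on $b$. The graphs of the first kind are pairwise inequivalent, so rigidity is not definable.

For global rigidity use $G_{a,b}^+$. List the vertices of the first part first, and let each $N_i$ consist of $v_i$ and boundary vertices. After one path vertex is added to the boundary, the same argument applies.

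### (d) No finite list of circuits

**Lemma 10.** *For $d\ge4$ there are arbitrarily large $\mathcal R_d$-circuits that are flats of $\mathcal R_d(K_n)$ for all large $n$.*

*Proof.* First let $d=4$, and fix $m\ge6$. Start with isolated vertices $u,u'$ and $a_i$, $i\in\mathbb Z_m$. Let $F$ be the union of the gadgets
$$\Gamma_i=D(a_{i-1},a_i;u,u')\quad(1\le i\le m-1),\qquad\Gamma_0=D(u,u';a_{m-1},a_0),$$
with coefficients $c_i$. Each gadget has thirteen vertices, counting its four old ones.

By vertex addition, the vectors $Y_i=(\varepsilon(a_i,u),\varepsilon(a_i,u'))$ can be prescribed freely before the gadgets are attached. The gadgets enforce
$$Y_{i-1}=c_iY_i\quad(1\le i\le m-1),\qquad Y_0,Y_{m-1}\in\langle(c_0,1)\rangle.\tag{12}$$
These $2m$ equations have rank $2m-1$. Omitting any one gadget leaves independent equations. By (G1) and (G2), $r_4(F)=|E(F)|-1$, and omitting any gadget leaves an independent graph. So $F$ contains exactly one circuit $C$, and $|C|\ge m$.

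We show that $E(F)$ is a flat. Edges with an end outside $V(F)$ are not in its closure, by vertex addition. It remains to find, for each nonadjacent pair $v,v'$ of $F$, a motion with $\varepsilon(v,v')\ne0$.

*Case 1: the pair is $a_iu$ or $a_iu'$.* Every coordinate of a nonzero solution of (12) is nonzero.

*Case 2: any other pair within one gadget.* Adding its four pairs from Case 1 turns the gadget into $K_{6,7}$, with $v,v'$ on the same side. There is a symmetric form $Q$ with $Q(p_v,p_{v'})=1$ and $Q(p_w,p_w)=0$ at all thirteen vertices $w$. To find it, first prescribe $Q$ on $\langle p_v,p_{v'}\rangle$. The symmetric forms whose restriction to this subspace is zero have dimension $12$, so by Lemma 4 they can correct the other eleven values.

Put $f_w=Q(p_w,\cdot)$ on one side of $K_{6,7}$ and $f_w=-Q(p_w,\cdot)$ on the other. This is a motion with $\varepsilon(v,v')=\pm2$. Extend it to the remaining $a_i$ with all $Y_i=0$, and then to the other gadgets by (G1).

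*Case 3: no gadget contains both vertices.* Then $v,v'\notin\{u,u'\}$. The gadgets form a cycle in which $a_i$ links $\Gamma_i$ to $\Gamma_{i+1}$. Move each $\Gamma_i$ trivially by the alternating form $\det(p_u,p_{u'},\kappa_i,\cdot,\cdot)$, where $\kappa_i\in\overline W=W/\langle p_u,p_{u'}\rangle$. These motions fit together whenever each $\kappa_{i+1}-\kappa_i$ is a multiple of $p_{a_i}$ in $\overline W$.

Choose $\Gamma_i\ni v$ and $\Gamma_j\ni v'$ as close as possible on the cycle, and let $a_s$ be a link on a shortest arc between them. By minimality, $a_s\notin\{v,v'\}$. The other arc has at least three links, whose vectors span $\overline W$. So the $\kappa$'s can be chosen with $\kappa_i-\kappa_j=p_{a_s}$. Then
$$\varepsilon(v,v')=\det(p_u,p_{u'},p_{a_s},p_v,p_{v'})\ne0.$$

Thus $E(F)$ is a flat. For $d>4$, replace $F$ by its iterated cone. By (1), this is again a flat with exactly one circuit, and that circuit contains $C$.

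Finally, if a flat contains exactly one circuit, that circuit is itself a flat. Any further element in its closure would lie in the original flat and create a second circuit there. ∎

Now let $\mathcal X$ be finite. Choose a circuit $C$ from Lemma 10 with more edges than any member of $\mathcal X$, and let $n$ be large. We may assume that $\mathcal R_d(K_n)$ is an $\mathcal X$-matroid.

Truncate $\mathcal R_d(K_n)$ to rank $|C|$. In the truncation, $C$ is both a circuit and a hyperplane. Relax it, that is, declare it to be a basis. Both operations preserve all circuits with fewer than $|C|$ elements. The result is an $\mathcal X$-matroid in which $C$ is independent, so $\mathcal R_d(K_n)$ is not the unique maximal one. (Circuit-hyperplane relaxation was used for the hyperconnectivity matroid in [GT].) ∎

## 7. Dimension three

The case $d=3$ remains open, and the construction fails there for a specific reason. The double gadget imposes two equations on the six strains among four vertices, so its core needs four nontrivial motions. In dimension four, the core $K_{6,5}$ has exactly $15-11=4$, one for each independent quadric through its vertices. In dimension three, the corresponding core $K_{5,4}$ has only $10-9=1$.

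If $\mathcal R_3$ equals the cofactor matroid characterized in [CJT], then rigidity has a good characterization for $d\le3$. By Theorem 2, finding one for any larger $d$ is equivalent to finding one for Edmonds' problem.

## References

[Ab] T. Abbott, *Generalizations of Kempe's universality theorem*, Master's thesis, MIT, 2008.

[AR] L. Asimow, B. Roth, The rigidity of graphs, *Trans. Amer. Math. Soc.* 245 (1978).

[BR] E. Bolker, B. Roth, When is a bipartite graph a rigid framework?, *Pacific J. Math.* 90 (1980).

[BT] D. Bulavka, M. Tancer, Maximal matroids and counterexamples, arXiv:2606.14663.

[CJT] K. Clinch, B. Jackson, S. Tanigawa, Abstract 3-rigidity and bivariate $C_2^1$-splines I, II, *Discrete Analysis* (2022).

[Co] R. Connelly, Generic global rigidity, *Discrete Comput. Geom.* 33 (2005).

[Cou] B. Courcelle, The monadic second-order logic of graphs I, *Inform. and Comput.* 85 (1990).

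[CJJT] J. Cruickshank, B. Jackson, T. Jordán, S. Tanigawa, Rigidity of graphs and frameworks: a matroid theoretic approach, arXiv:2508.11636.

[Ed] J. Edmonds, Systems of distinct representatives and linear algebra, *J. Res. Nat. Bur. Standards* 71B (1967).

[GJ] D. Garamvölgyi, T. Jordán, Minimally globally rigid graphs, arXiv:2202.11617.

[GJJ] D. Garamvölgyi, B. Jackson, T. Jordán, Sparsity, stress-independence and globally linked pairs in graph rigidity theory, arXiv:2509.03150.

[GHT] S. Gortler, A. Healy, D. Thurston, Characterizing generic global rigidity, *Amer. J. Math.* 132 (2010).

[GT] *Generic tensor products are not maximal*, arXiv:2610.37616.

[He] B. Hendrickson, Conditions for unique graph realizations, *SIAM J. Comput.* 21 (1992).

[JJ] B. Jackson, T. Jordán, Connected rigidity matroids and unique realizations of graphs, *J. Combin. Theory Ser. B* 94 (2005).

[JaT] B. Jackson, S. Tanigawa, Maximal matroids in weak order posets, arXiv:2102.09901.

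[JoT] T. Jordán, S. Tanigawa, Characterizing globally linked pairs in graphs, arXiv:2603.25428.

[KI] V. Kabanets, R. Impagliazzo, Derandomizing polynomial identity tests means proving circuit lower bounds, *Comput. Complexity* 13 (2004).

[KM] M. Kapovich, J. Millson, Universality theorems for configuration spaces of planar linkages, *Topology* 41 (2002).

[La] G. Laman, On graphs and rigidity of plane skeletal structures, *J. Engrg. Math.* 4 (1970).

[LY] L. Lovász, Y. Yemini, On generic rigidity in the plane, *SIAM J. Algebraic Discrete Methods* 3 (1982).

[MV] M. Mahajan, V. Vinay, Determinant: combinatorics, algorithms, and complexity, *Chicago J. Theoret. Comput. Sci.* (1997).

[PG] H. Pollaczek-Geiringer, Über die Gliederung ebener Fachwerke, *Z. Angew. Math. Mech.* 7 (1927).

[Sa] J. Saxe, Embeddability of weighted graphs in $k$-space is strongly NP-hard, *Proc. 17th Allerton Conference* (1979).

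[Ta] S. Tanigawa, Sufficient conditions for the global rigidity of graphs, *J. Combin. Theory Ser. B* 113 (2015); arXiv:1403.3742.

[Va] L. Valiant, Completeness classes in algebra, *Proc. 11th STOC* (1979).

[Vi] S. Villányi, Every $d(d+1)$-connected graph is globally rigid in $\mathbb R^d$, arXiv:2312.02028.

[W1] W. Whiteley, Cones, infinity and 1-story buildings, *Structural Topology* 8 (1983).

[W2] W. Whiteley, Infinitesimal motions of a bipartite framework, *Pacific J. Math.* 110 (1984).
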